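\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),itemsep=2pt}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
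\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\Sv}{S_{\mathbb V}}
\newcommand{\LA}{\Lambda_{\mathcal A}}
\newcommand{\eA}{e_{\mathcal A}}
\newcommand{\EA}{\mathscr E_{\mathcal A}}
\newcommand{\SA}{\mathscr S_{\mathcal A}}
\newcommand{\Wh}{\mathscr W}
\newcommand{\Meas}{\mathcal M}
\newcommand{\Leb}{\mathscr L^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dpr}[1]{\langle #1\rangle}

\title{Rigidity of $\mathcal A$-free concentrations\\ for operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be a homogeneous linear differential operator with constant coefficients, of any order and not necessarily of constant rank. We prove that a bounded $\A$-free sequence cannot concentrate if it approaches, in $L^1$, a closed convex cone that contains no line and meets the wave cone only at the origin. Locally, such a sequence is the sum of a bounded sequence in $L^p$, for some $p>1$, and of measures whose mass tends to zero. This removes the aperture and rank hypotheses from a theorem of Arroyo-Rabasa and Aussedat, and the restriction to first order from a theorem of Gennaioli and Rindler. The proof rests on a covering theorem, which also gives the vanishing mass theorem in every order. For constant-rank operators we then determine all concentration profiles, and all cones that prevent concentration. Finally, we show that $p$ admits no lower bound greater than $1$ in terms of $d$ and the order alone.
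\end{abstract}

\section{Introduction}

A linear PDE limits the directions in which a vector measure can be singular. The first result of this kind was Alberti's rank-one theorem for derivatives of $BV$ maps \cite{Alberti}. To state its general form, fix finite-dimensional Euclidean spaces $\V,\W$ and an operator of order $k\ge1$ on $\R^d$,
\begin{equation}\label{eq:A}
\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,\qquad A_\alpha\in\mathrm{Hom}(\V,\W).
\end{equation}
Its symbol and its wave cone are
\[
\mathbb A(\xi)=\sum_{|\alpha|=k}A_\alpha\xi^\alpha,\qquad \LA=\bigcup_{|\xi|=1}\ker\mathbb A(\xi).
\]
The operator has \emph{constant rank} if the rank of $\mathbb A(\xi)$ is the same for all $\xi\neq0$.

\begin{theorem}[De Philippis--Rindler \cite{DPR}]\label{thm:DPR}
If $\Omega\subset\R^d$ is open and $\mu\in\Meas(\Omega;\V)$ satisfies $\A\mu=0$, then $\frac{d\mu}{d|\mu|}\in\LA$ almost everywhere with respect to $|\mu^s|$.
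\end{theorem}

The corresponding question for sequences concerns a closed cone $\K\subset\V$ and the system
\begin{equation}\label{eq:system}
\A\mu_j=0,\qquad \sup_j|\mu_j|(\Omega)<\infty,\qquad
\int_\Omega\dist\Big(\frac{d\mu_j}{d|\mu_j|},\K\Big)\,d|\mu_j|\to0 .
\end{equation}
We say that $(\mu_j)$ \emph{does not concentrate} if, on each compact subset of $\Omega$, the singular parts tend to zero in mass and the densities are equi-integrable. For which cones does \eqref{eq:system} force this?

The proof of Theorem~\ref{thm:DPR} treats a half-line outside $\LA$. Arroyo-Rabasa and Aussedat \cite[Theorem~C]{AA} treat constant-rank operators and acute convex cones that lie very close to a subspace $H$ with $H\cap\LA=\{0\}$. The angle they allow between $\K$ and $H$ is a small multiple of $d(H,\LA)^{\lfloor d/2\rfloor+2}$, where
\[
d(H,\LA)=\inf\{\dist(X,\LA):X\in H,\ |X|=1\}.
\]
Gennaioli and Rindler \cite{GR} removed the bound on the angle for constant-rank operators of first order. Their heat-flow argument uses $k=1$.

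The purpose of this paper is to remove the restrictions on the aperture, the order and the rank together, and to show that the remaining hypotheses are necessary.

\subsection{Setup and main results}

Unless we say otherwise, $\A$ is an arbitrary operator of the form \eqref{eq:A}. We allow right-hand sides, and consider finite measures $\mu$ with
\begin{equation}\label{eq:inhom}
\A\mu=\sum_{|\beta|\le k}\partial^\beta\sigma_\beta\quad\text{in }\Omega,\qquad \sigma_\beta\in\Meas(\Omega;\W).
\end{equation}
A sequence $(\mu_j)$ is \emph{asymptotically $\A$-free} if it solves \eqref{eq:inhom} with data $\sigma_{j,\beta}$, all the measures $\mu_j,\sigma_{j,\beta}$ have uniformly bounded mass, and $|\sigma_{j,\beta}|(\Omega)\to0$ for $|\beta|=k$. Bounded $\A$-free sequences are a special case.

We write $|E|$ for the Lebesgue measure of $E$ and $\Sv$ for the unit sphere of $\V$. If $f$ is continuous and positively $1$-homogeneous, $f(\mu)$ denotes the measure $f(\frac{d\mu}{d|\mu|})|\mu|$. The function
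\[
\eA(X)=\min_{|\xi|=1}|\mathbb A(\xi)X|
\]
is Lipschitz, positively $1$-homogeneous, and vanishes exactly on $\LA$.

Our basic result says that any small set can be covered by cubes, of small total volume, on which the \emph{averages} of $\mu$ are close to the wave cone.

\begin{thmx}[Covering theorem]\label{thm:cover}
There is a constant $C_0=C_0(\A)$ with the following property. Let $0<\eps<1$, let $L=\exp(C_0\eps^{-2d-9})$, and let $E\subset\R^d$ be an open set of finite measure. Then there is an open set $G\supset E$ with $|G|\le L|E|$ such that, for every solution $\mu$ of \eqref{eq:inhom} in $\R^d$, some countable family $\mathscr Q$ of disjoint cubes satisfies $E\subset\bigcup\mathscr Q\subset G$ and
\begin{equation}\label{eq:cover}
\sum_{Q\in\mathscr Q}\eA(\mu(Q))\le\eps\,|\mu|(G)+2\sum_{|\beta|\le k}|G|^{\frac{k-|\beta|}{d}}\,|\sigma_\beta|(G).
\end{equation}
\end{thmx}

The idea is to surround $E$ by many nested sets, each sparse in the next, and to average the polar of $\mu$ over their Whitney cubes. These averages form a bounded martingale with respect to $|\mu|$, so at some generation they barely change. On the other hand, a Calder\'on--Zygmund estimate shows that an average lying away from $\LA$ must change when the mass passes to a much smaller set. The equation is used only in this last estimate, where its order plays no role.

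\subsubsection*{Concentration profiles and the spreading inequality}

A subsequence of a bounded sequence of measures generates a generalized Young measure $(\nu_x,\lambda,\nu_x^\infty)$; see Section~\ref{sec:YM}. The \emph{concentration profile} $\nu_x^\infty\in\Prob(\Sv)$ records the directions in which mass concentrates at $x$. Writing $\bar\nu$ for the barycenter of $\nu$, put
\[
\EA=\{\nu\in\Prob(\Sv):\bar\nu\in\LA\},\qquad \V_\A=\operatorname{span}\LA ,
\]
and let $\SA$ be the weak-$*$ closed convex hull of $\EA$. Since $\EA$ is compact, $\SA$ consists of the superpositions
\begin{equation}\label{eq:superpos}
\nu=\int_{\EA}\nu'\,d\pi(\nu'),\qquad\pi\in\Prob(\EA).
\end{equation}

\begin{thmx}[Structure of concentrations]\label{thm:profiles}
Let $\Omega$ be a nonempty bounded open set.
\begin{enumerate}
\item If an asymptotically $\A$-free sequence generates $(\nu_x,\lambda,\nu_x^\infty)$, then $\nu_x^\infty\in\SA$ for $\lambda$-almost every $x\in\Omega$.
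\item If $d\ge2$ and $\nu\in\SA$, then some asymptotically $\A$-free sequence generates $(\delta_0,\Leb,\nu)$.
\item Suppose that $\A$ has constant rank. The profiles of bounded $\A$-free sequences belong, $\lambda$-almost everywhere in $\Omega$, to $\{\nu\in\SA:\spt\nu\subset\V_\A\}$. For each $\nu$ in this set, $(\delta_0,\Leb,\nu)$ is generated by smooth $\A$-free fields $v_j$ with $|\{v_j\ne0\}|\to0$.
\end{enumerate}
\end{thmx}

Part (i) is the statement of Bouchitt\'e's vanishing mass conjecture, for operators of every order. Part (iii) identifies the convex compact set of \cite[Theorem~A]{AA} without reference to quasiconvexity. We also obtain the spreading inequality of \cite[Theorem~B]{AA} with its best constant.

\begin{corollary}[Sharp spreading inequality]\label{cor:spread}
Let $\nu\in\SA$, let $H\ne\{0\}$ be a subspace of $\V$ with orthogonal projection $P_H$, and let $a=d(H,\LA)$. Then
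\[
a\,|P_H\bar\nu|\le\sqrt{1-a^2}\int_{\Sv}\dist(X,H)\,d\nu(X).
\]
If $\LA\neq\{0\}$, equality holds for a Dirac mass at a unit vector of $\LA$. Moreover, if $\bar\nu\neq0$, the variance of $\nu$ satisfies $1-|\bar\nu|^2\ge d(\R\bar\nu,\LA)^2$.
\end{corollary}

\subsubsection*{Cones of arbitrary aperture}

Call a cone $\K\subset\V$ \emph{admissible} if it is closed and convex and
\[
\K\cap\LA=\{0\},\qquad\K\cap(-\K)=\{0\}.
\]
In this case the compact set $\conv(\K\cap\Sv)$ is disjoint from $\LA$, so there is $\delta\in(0,1]$ with
\begin{equation}\label{eq:delta}
\eA\ge\delta\quad\text{on }\conv(\K\cap\Sv).
\end{equation}
The following is our main theorem.

\begin{thmx}[Compensated compactness on admissible cones]\label{thm:main}
There are constants $c,C>0$, depending only on $\A$, for which the following holds. Let $\K$ be admissible, let $\delta$ be as in \eqref{eq:delta}, and put $\theta=c\,\delta^{2d+9}<1$ and $p_0=1/(1-\theta)$. Let $\mu$ solve \eqref{eq:inhom} in an open set $\Omega$, and write
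\[
N=|\mu|(\Omega)+\sum_{|\beta|\le k}|\sigma_\beta|(\Omega),\qquad
D=\dist(\mu,\K)+\sum_{|\beta|=k}|\sigma_\beta| .
\]
For each $\Omega'\Subset\Omega$ there is $C_1=C_1(\A,\delta,\Omega',\Omega)$ such that:
\begin{enumerate}
\item $|\mu|(E)\le C_1N|E|^\theta+C\delta^{-1}D(\Omega)$ for every Borel set $E\subset\Omega'$;
\item $\mu=g\Leb+b$ in $\Omega'$, where $\|g\|_{L^{p_0,\infty}(\Omega')}\le C_1N$ and $|b|(\Omega')\le C\delta^{-1}D(\Omega)$;
\item if $1<p<p_0$ and $D\in L^p(\Omega)$, then $\mu\in L^p(\Omega')$ and $\|\mu\|_{L^p(\Omega')}\le C_2(N+\|D\|_{L^p(\Omega)})$, where $C_2=C_2(\A,\delta,\Omega',\Omega,p)$.
\end{enumerate}
Consequently, an asymptotically $\A$-free sequence with $\dist(\mu_j,\K)(\Omega)\to0$ does not concentrate, and $|\mu_j^s|(\Omega)\to0$. If also $\mu_j\overset*\rightharpoonup\mu$, then $\mu=v\Leb$ with $v\in L^1(\Omega)\cap L^p_{\rm loc}(\Omega)$ for all $p<p_0$, and the densities of $\mu_j$ converge weakly to $v$ in $L^1_{\rm loc}(\Omega)$.
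\end{thmx}

Every cone considered in \cite[Theorem~C]{AA} is admissible, so that theorem is contained in the last assertion. The next result describes how far Theorem~\ref{thm:main} is optimal. We say that a closed cone $\K$ \emph{prevents concentration} in a class of sequences if no sequence of the class with $\dist(\mu_j,\K)(\Omega)\to0$ concentrates.

\begin{thmx}[Optimality]\label{thm:optimal}
Let $\Omega$ be a nonempty bounded open set. In \textup{(i)} and \textup{(ii)}, $\K$ is any closed cone, not necessarily convex.
\begin{enumerate}
\item If $d\ge2$, then $\K$ prevents concentration of asymptotically $\A$-free sequences if and only if $\conv(\K\cap\Sv)\cap\LA=\emptyset$, that is, if and only if $\K$ lies in an admissible cone.
\item If $\A$ has constant rank, then $\K$ prevents concentration of bounded $\A$-free sequences if and only if $\conv(\K\cap\V_\A\cap\Sv)\cap\LA=\emptyset$.
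\item Let $d,m\ge2$, let $\A=\curl$ on $\R^{m\times d}$, and let $p>m/(m-1)$. There are an admissible cone $\K$ and smooth maps $u_j:\R^d\to\R^m$ whose gradients take values in $\K$, equal a fixed matrix outside $(0,1)^d$, and are bounded in $L^1((0,1)^d)$ but unbounded in $L^{p,\infty}((0,1)^d)$.
\end{enumerate}
\end{thmx}

By (iii), no exponent $p_0>1$ depending only on $d$ and $k$ can serve in Theorem~\ref{thm:main}.

\begin{remark}
The rank hypothesis in (ii) cannot be omitted. Let $\A(u_1,u_2)=(\partial_1u_1,\partial_2u_2)$ on $(0,1)^2$ and $\K=\R(1,1)$. The condition in (ii) fails. However, an $\A$-free field has the form $(f(x_2),g(x_1))$, and if $f(x_2)-g(x_1)$ is small in mass, then both components are close in mass to a constant.
\end{remark}

\begin{example}[Gradients]\label{ex:bubble}
A bound $\dist(v_j,\LA)\ge\delta|v_j|$ does not by itself prevent concentration, even for smooth fields. Let $u:\mathbb C\to S^2\subset\R^3$ be the composition of $z\mapsto z^2$ with the inverse stereographic projection. Both singular values of $\nabla u(z)$ equal $4|z|/(1+|z|^4)$, which is integrable on $\R^2$. The smooth curl-free fields $v_j(x)=j^2\nabla u(jx)$ are therefore bounded in $L^1$ and concentrate at the origin. Their distance to the rank-one matrices is $|v_j|/\sqrt2$ at every point.
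\end{example}

\subsection{State of the art}

For operators of arbitrary order, the earlier results are perturbative or concern particular operators. Arroyo-Rabasa, De Philippis, Hirsch, Rindler and Skorobogatova \cite{ADHRS} prove higher integrability when the polar is uniformly close to a suitable cone. Bate and Weigt \cite{BW} prove a decomposition of the type in Theorem~\ref{thm:main}(ii) when $\K$ is a half-line. The paper \cite{AA} allows $L^1$ errors around thin cones. Large cones for special operators appear in the work of Serre \cite{Serre} and of Guerra, Rai\c{t}\u{a} and Schrecker \cite{GRS}, who also show that the best exponent depends on the cone.

Much more is known for $k=1$. Gennaioli and Rindler \cite[Theorems~1.6, 1.7 and 1.9]{GR} prove Theorem~\ref{thm:profiles}(i) for $\A$-free sequences tending to zero in measure, and its converse under constant rank and $\V_\A=\V$. Under constant rank they also prove equi-integrability for all admissible cones, and an $L^p$ bound when the polar lies exactly in $\K$. Arroyo-Rabasa, Nobili and Violo \cite{ANV} realize the profiles of the divergence by fields that vanish outside small sets. De Philippis, Gennaioli, Pigati and Rindler \cite[Theorem~1.4]{DGPR} obtain weak $L^p$ bounds for all first-order operators under the exact constraint. Their result also covers lower-dimensional parts of the measure, which we do not study. They ask in \cite[Remark~1.5]{DGPR} whether the exponent can be raised to the natural endpoint, which is $d/(d-1)$ in the top-dimensional case. Theorem~\ref{thm:optimal}(iii) with $m>d$, after a cut-off, shows that in this case it cannot.

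Two questions of Rindler are recorded in \cite[Section~1.2]{AA}. The first asks whether the distance of the polar to $\LA$ controls how close $\mu$ is to being singular. Theorem~\ref{thm:main}(i) gives such control relative to every admissible cone. The second asks whether bounded smooth $\A$-free sequences with $\dist(v_j,\LA)\ge\delta|v_j|$ are equi-integrable. Example~\ref{ex:bubble}, a standard harmonic-map bubble, shows that they need not be.

Several ingredients of our proofs come from earlier work. Combining a weak $(1,1)$ estimate with positivity is the idea of \cite{DPR}, made quantitative in \cite{BW}. Our martingale increments are a discrete counterpart of the heat-flow energy in \cite{GR}, which is also the source of the duality description of $\SA$. Random dyadic grids are due to Nazarov, Treil and Volberg \cite{NTV}. The constructions use Rai\c{t}\u{a}'s potentials \cite{Raita}, the convexity theorem of Kirchheim and Kristensen \cite{KK}, envelopes as in \cite{FM}, and staircase laminates as introduced by Faraco \cite{Faraco}.

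We do not determine the best exponent for a given pair $(\A,\K)$. The power $2d+9$ is not optimized, and we do not know whether, for a fixed $\A$, the exponent $p_0$ can be chosen independently of $\K$.

\subsection*{Structure of the paper}

Section~\ref{sec:prel} collects standard tools. Theorem~\ref{thm:cover} is proved in Section~\ref{sec:cover}, and Section~\ref{sec:constr} contains the constructions. The remaining results are proved in Section~\ref{sec:proofs}. The appendix verifies a multiplier estimate. Theorem~\ref{thm:DPR} is not used in any proof.

\section{Preliminaries}\label{sec:prel}

The letter $C$ denotes constants that depend only on $\A$, and hence possibly on $d$ and $k$. They may change from line to line. We write $\|\mu\|=|\mu|(\R^d)$ and $\dpr{f,\nu}=\int f\,d\nu$.

\subsection{Cut-offs and the extended operator}\label{sec:ext}

Let $\mu$ solve \eqref{eq:inhom} and let $\chi\in C_c^\infty(\Omega)$. Apply the identity
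\[
\chi\,\partial^\beta\sigma=\sum_{\gamma\le\beta}(-1)^{|\gamma|}\binom\beta\gamma\partial^{\beta-\gamma}\big((\partial^\gamma\chi)\sigma\big)
\]
to both sides of the equation. It shows that $\chi\mu$ solves \eqref{eq:inhom} in $\R^d$ with data $\sigma'_\beta$ such that
\begin{equation}\label{eq:cutoff}
\sigma'_\beta=\chi\sigma_\beta\ \text{ if }|\beta|=k,\qquad
\sum_{|\beta|<k}\|\sigma'_\beta\|\le C\|\chi\|_{C^k}\Big(|\mu|+\sum_{|\beta|\le k}|\sigma_\beta|\Big)(\spt\chi).
\end{equation}

The data of top order can be treated as unknowns. For pairs $(X,S)$, with $X\in\V$ and $S=(S_\beta)_{|\beta|=k}$, $S_\beta\in\W$, define
\[
\tilde\A(X,S)=\A X-\sum_{|\beta|=k}\partial^\beta S_\beta .
\]
Then
\begin{equation}\label{eq:ext}
e_{\tilde\A}(X,0)=\eA(X),\qquad \eA(X)\le e_{\tilde\A}(X,S)+\sum_{|\beta|=k}|S_\beta| .
\end{equation}
The symbol of $\tilde\A$ is onto for $\xi\ne0$, so $\tilde\A$ has constant rank. In the coordinates $(X,T)$ with $T_\beta=A_\beta X-S_\beta$, this symbol is $\sum\xi^\beta T_\beta$. If $d\ge2$, each monomial $\xi^\beta$ vanishes at some $\xi\neq0$, so $\Lambda_{\tilde\A}$ contains every $(X,T)$ with at most one nonzero $T_\beta$. Thus $\Lambda_{\tilde\A}$ spans the whole space when $d\ge2$.

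\subsection{Whitney cubes}

Cubes have sides parallel to the axes and are half-open unless we say otherwise. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $aQ$ is its concentric dilate. For a finite positive measure $w$, let $Mw(x)$ be the supremum of $w(R)/|R|$ over the open cubes $R\ni x$. The set $\{Mw>s\}$ is open and has measure at most $3^d\|w\|/s$.

Fix a translate of the dyadic grid. For an open set $O$ of finite measure, let $\Wh(O)$ be the family of maximal cubes $Q$ of the grid with $3Q\subset O$. Let $r_O(x)$ be the distance from $x$ to $\R^d\setminus O$ in the maximum norm.

\begin{lemma}\label{lem:whitney}
\begin{enumerate}
\item $\Wh(O)$ is a partition of $O$. If $O'\subset O$ is open, each cube of $\Wh(O')$ lies in a cube of $\Wh(O)$.
\item If $x\in Q\in\Wh(O)$, then $\ell(Q)\le r_O(x)\le4\ell(Q)$.
\item If $O\supset\{Mw>s\}$, then $w(Q)\le8^ds|Q|$ for all $Q\in\Wh(O)$.
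\item For every Borel set $U$ and $s>0$, we have $w(U)\le8^ds\,(|U|+|\{Mw>s\}|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the lower bound in (ii) follow from the definition. By maximality, the triple of the parent of $Q$ contains a point $y\notin O$. This point is within $4\ell(Q)$ of $x$, which gives (ii). It also lies in the interior of $8Q$, and in (iii) it satisfies $Mw(y)\le s$, which gives (iii). For (iv), sum (iii) over $\Wh(O)$ for an open set $O\supset U\cup\{Mw>s\}$, and take the infimum of $|O|$.
\end{proof}

\subsection{Ellipticity along a ray}

If $Z\notin\LA$, the operator $w\mapsto\A(Zw)$ is elliptic on scalar measures. We need the following standard consequence, which is proved in Appendix~\ref{app}. Put $q=1+\frac1{2d}$.

\begin{lemma}\label{lem:multiplier}
Let $0<\eps\le1$, and let $Z\in\V$ satisfy $|Z|\le1$ and $\eA(Z)\ge\eps$. There are a constant $\varpi=C\eps^{-d-3}\ge2$ and Schwartz kernels $\Gamma_t:\R^d\to\V^*$, $t>0$, such that the following hold with $T^*\tau=\sup_{t>0}|\Gamma_t*\tau|$.
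\begin{enumerate}
\item $|\nabla\Gamma_t(x)|\le\varpi|x|^{-d-1}$ for all $t>0$ and $x\neq0$.
\item $|\{T^*\tau>s\}|\le\varpi\|\tau\|/s$ for all $\tau\in\Meas(\R^d;\V)$ and $s>0$.
\item If $w\ge0$, $\tau$ and $\sigma_\beta$ are finite measures on $\R^d$ with
\begin{equation}\label{eq:ray}
\A(Zw+\tau)=\sum_{|\beta|<k}\partial^\beta\sigma_\beta ,
\end{equation}
then $Mw\le T^*\tau+g$, where $\|g\|_{L^q}\le\varpi\big(\|w\|+\sum_{|\beta|<k}\|\sigma_\beta\|\big)$.
\end{enumerate}
\end{lemma}

\subsection{Young measures}\label{sec:YM}

Let $\mathbf E(\V)$ be the space of continuous $F:\V\to\R$ for which $F(tX)/t$ converges, uniformly for $X\in\Sv$, as $t\to\infty$. The limit $F^\infty$ is extended $1$-homogeneously. Every sequence $\mu_j=u_j\Leb+\mu_j^s$ of bounded mass has a subsequence that \emph{generates} a triple $(\nu_x,\lambda,\nu_x^\infty)$; see \cite{AB,KR}. Here $\nu_x\in\Prob(\V)$ satisfies $\int_\Omega\dpr{|\cdot|,\nu_x}\,dx<\infty$, $\lambda$ is a finite positive measure, $\nu_x^\infty\in\Prob(\Sv)$, and
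\begin{equation}\label{eq:YM}
\int\psi F(u_j)\,dx+\int\psi\,dF^\infty(\mu_j^s)\longrightarrow\int\psi\dpr{F,\nu_x}\,dx+\int\psi\dpr{F^\infty,\nu_x^\infty}\,d\lambda
\end{equation}
for all $\psi\in C_c(\Omega)$ and $F\in\mathbf E(\V)$. We disregard concentration on $\partial\Omega$. Testing with $F(X)=(|X|-R)_+$ shows that a sequence does not concentrate if and only if $\lambda(\Omega)=0$ for every triple generated by a subsequence.

\section{The covering theorem}\label{sec:cover}

\subsection{Averages away from the wave cone must change}

In the next estimate it is essential that only the averages $\tau(P)$ appear on the right, and not the masses $|\tau|(P)$. Put $\kappa=1/(3d+1)$.

\begin{proposition}\label{prop:ray}
Let $\eps$ and $Z$ be as in Lemma~\ref{lem:multiplier}. Let $w\ge0$, $\tau$ and $\sigma_\beta$ be finite measures satisfying \eqref{eq:ray} and $|\tau|\le2w$, and put $N=\|w\|+\sum_{|\beta|<k}\|\sigma_\beta\|$. If $\mathscr P$ is a family of disjoint cubes whose union $U$ has finite measure, then
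\[
\|w\|\le C\eps^{-d-3}\Big(w(\R^d\setminus U)+\sum_{P\in\mathscr P}|\tau(P)|+|U|^\kappa N\Big).
\]
\end{proposition}

\begin{proof}
Let $\eta=|U|^\kappa$. We may assume $N>0$ and $0<\eta\le1/2$, since otherwise the claim is trivial. Write $\tau=\tau_0+\sum_P\tau_P$, where $\tau_P=\mathbf 1_P\tau-\tau(P)\delta_{x_P}$. Then
\[
\|\tau_0\|\le2w(\R^d\setminus U)+\sum_P|\tau(P)| .
\]
For $x\notin\eta^{-1}P$, Lemma~\ref{lem:multiplier}(i) gives
\[
|\Gamma_t*\tau_P(x)|=\Big|\int_P\big(\Gamma_t(x-y)-\Gamma_t(x-x_P)\big)\,d\tau(y)\Big|\le\frac{C\varpi\,\ell(P)\,w(P)}{|x-x_P|^{d+1}} .
\]
Let $U^*=\bigcup_P\eta^{-1}P$. Integrating and summing over $P$, we get
\[
\int_{\R^d\setminus U^*}\sum_PT^*\tau_P\,dx\le C\varpi\eta N,\qquad |U^*|\le\eta^{-d}|U|=\eta^{2d+1}.
\]
By Lemma~\ref{lem:multiplier}(iii), $Mw\le T^*\tau_0+\sum_PT^*\tau_P+g$. Lemma~\ref{lem:multiplier}(ii) and Chebyshev's inequality now give, for every $s>0$,
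\[
s\,|\{Mw>s\}|\le s\eta^{2d+1}+C\varpi\|\tau_0\|+C\varpi\eta N+Cs^{1-q}(\varpi N)^q .
\]
Choose $s=\varpi N\eta^{-2d}$. Then $s\eta^{2d+1}$ and $s^{1-q}(\varpi N)^q$ both equal $\varpi\eta N$, and $s|U|\le\varpi\eta N$. By Lemma~\ref{lem:whitney}(iv), $w(U)\le C\varpi(\|\tau_0\|+\eta N)$. Adding $w(\R^d\setminus U)$ finishes the proof.
\end{proof}

We now localize. Let $\mu$ solve \eqref{eq:inhom} in $\R^d$ with $\sigma_\beta=0$ for $|\beta|=k$, and let $w=|\mu|$. For a cube $Q$ and $0<\rho\le1/2$, put
\[
Z_Q=\frac{\mu(Q)}{w(Q)},\qquad Q^\rho=Q\setminus(1-\rho)Q,\qquad N(Q)=w(Q)+\sum_{|\beta|<k}\ell(Q)^{k-|\beta|}|\sigma_\beta|(Q),
\]
with $Z_Q=0$ if $w(Q)=0$.

\begin{corollary}\label{cor:local}
Suppose that $\eA(Z_Q)\ge\eps$, where $0<\eps\le1$. If $\mathscr P$ is a family of disjoint cubes with union $U\subset Q$, then
\[
w(Q)\le C\eps^{-d-3}\Big(w(Q\setminus U)+w(Q^\rho)+\sum_{P\in\mathscr P}w(P)|Z_P-Z_Q|+\rho^{-k}\Big(\frac{|U|}{|Q|}\Big)^{\kappa}N(Q)\Big).
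\]
\end{corollary}

\begin{proof}
Pushing forward by $x\mapsto(x-x_Q)/\ell(Q)$ preserves \eqref{eq:inhom} once $\sigma_\beta$ is multiplied by $\ell(Q)^{k-|\beta|}$. So we may assume $\ell(Q)=1$. Choose a smooth $\chi$, supported in the interior of $Q$, with $0\le\chi\le1$, $\chi=1$ on $(1-\rho)Q$ and $\|\chi\|_{C^k}\le C\rho^{-k}$.

Put $w'=\chi w$ and $\tau=\chi(\mu-Z_Qw)$. Then $|\tau|\le2w'$ and $Z_Qw'+\tau=\chi\mu$. By \eqref{eq:cutoff}, Proposition~\ref{prop:ray} applies to $w'$ and $\tau$, with $N\le C\rho^{-k}N(Q)$. It remains to note that
\[
w(Q)\le\|w'\|+w(Q^\rho),\qquad |\tau(P)|\le w(P)|Z_P-Z_Q|+2w(P\cap Q^\rho).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

It suffices to consider the case where $\sigma_\beta=0$ for $|\beta|=k$, and to prove there, for every operator, that
\begin{equation}\label{eq:cover2}
\sum_{Q\in\mathscr Q}\eA(\mu(Q))\le\eps\mathcal N,\qquad\mathcal N=|\mu|(G)+\sum_{|\beta|<k}|G|^{\frac{k-|\beta|}d}|\sigma_\beta|(G).
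\end{equation}
Indeed, \eqref{eq:cover} follows from \eqref{eq:ext} and from \eqref{eq:cover2} applied to $\tilde\A$ and the measure $(\mu,(\sigma_\beta)_{|\beta|=k})$. We assume $E\neq\emptyset$ and keep the notation of Corollary~\ref{cor:local}.

\medskip\noindent\emph{Step 1: nested sets.}
Let $n\ge4$ be an integer, to be fixed in Step~4. Put $\rho=n^{-1/2}$, and define $t\in(0,1)$ by $\rho^{-k}(8^dt)^\kappa=\rho$. Let
\[
E_0=E,\qquad E_m=\{M\mathbf 1_{E_{m-1}}>t\}\quad(1\le m\le n),\qquad G=E_n .
\]
These sets are open and increasing, and $|G|\le(3^d/t)^n|E|$.

For any translate of the dyadic grid, write $\Wh_m=\Wh(E_m)$. For $Q\in\Wh_m$ with $m\ge1$, let $\mathscr P(Q)$ be the family of cubes of $\Wh_{m-1}$ contained in $Q$. By Lemma~\ref{lem:whitney}(i) and (iii),
\begin{equation}\label{eq:sparse}
\bigcup\mathscr P(Q)=Q\cap E_{m-1},\qquad|Q\cap E_{m-1}|\le8^dt|Q| .
\end{equation}

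\medskip\noindent\emph{Step 2: choice of the grid.}
Take an integer $J$ with $2^J\ge|G|^{1/d}$, and translate the dyadic grid by a vector chosen uniformly at random in $[0,2^J)^d$. Fix $x\in E_m$ and let $r=r_{E_m}(x)$, so that $r\le2^J$.

By Lemma~\ref{lem:whitney}(ii), the cube of $\Wh_m$ containing $x$ has side in $[r/4,r]$. This interval contains at most three powers of two, and it does not depend on the grid. For each of these side lengths, the position of $x$ in the grid cube $Q$ that contains it is uniformly distributed. Hence $x\in Q^\rho$ with probability $1-(1-\rho)^d\le d\rho$. By Fubini's theorem, we can fix a grid for which
\begin{equation}\label{eq:bdry}
\sum_{m=1}^n\sum_{Q\in\Wh_m}w(Q^\rho)\le3d\rho n\,w(G).
\end{equation}

\medskip\noindent\emph{Step 3: orthogonality.}
Let $z=d\mu/dw$ and
\[
v_m=\sum_{Q\in\Wh_m}\int_Q|z-Z_Q|^2\,dw\in[0,w(G)] .
\]
Since $Z_P$ is the $w$-average of $z$ over $P$, we have
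\[
\int_P|z-Z_Q|^2\,dw=\int_P|z-Z_P|^2\,dw+w(P)|Z_P-Z_Q|^2 .
\]
It follows that $\sum_{Q\in\Wh_m}\sum_{P\in\mathscr P(Q)}w(P)|Z_P-Z_Q|^2\le v_m-v_{m-1}$. We sum over $m$ and use the Cauchy--Schwarz inequality to get
\begin{equation}\label{eq:incr}
\sum_{m=1}^n\sum_{Q\in\Wh_m}\sum_{P\in\mathscr P(Q)}w(P)|Z_P-Z_Q|\le\sqrt n\,w(G).
\end{equation}

\medskip\noindent\emph{Step 4: choice of the generation.}
The sets $E_m\setminus E_{m-1}$ are disjoint. Together with \eqref{eq:bdry} and \eqref{eq:incr}, this gives an index $m\in\{1,\dots,n\}$ such that
\[
\sum_{Q\in\Wh_m}\Big(w(Q\setminus E_{m-1})+w(Q^\rho)+\sum_{P\in\mathscr P(Q)}w(P)|Z_P-Z_Q|\Big)\le(3d+2)\rho\,w(G).
\]
Let $\mathscr Q=\Wh_m$. Its union $E_m$ lies between $E$ and $G$, and $\sum_{Q\in\mathscr Q}N(Q)\le\mathcal N$.

Apply Corollary~\ref{cor:local}, with $\eps/2$ in place of $\eps$ and with the family $\mathscr P(Q)$, to each $Q\in\mathscr Q$ with $\eA(Z_Q)\ge\eps/2$. By \eqref{eq:sparse} and the choice of $t$, these cubes have total $w$-measure at most $C\eps^{-d-3}\rho\,\mathcal N$. Since $\eA(\mu(Q))=w(Q)\eA(Z_Q)$ and $\eA(Z_Q)\le C$, we obtain
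\[
\sum_{Q\in\mathscr Q}\eA(\mu(Q))\le\frac\eps2\,w(G)+C\eps^{-d-3}n^{-1/2}\mathcal N .
\]
This implies \eqref{eq:cover2} if $n=\lceil C'\eps^{-2d-8}\rceil$ with $C'=C'(\A)$ large enough. Finally,
\[
\log\big((3^d/t)^n\big)\le Cn\log n\le C_0\eps^{-2d-9}.
\]
The set $G$ depends only on $E$, $\eps$ and $\A$, as required. \qed

\section{Constructions}\label{sec:constr}

We use two published results.
\begin{itemize}
\item \cite[Theorem~1]{Raita}: if $\A$ has constant rank, there is a homogeneous constant-coefficient operator $\B$ whose symbol satisfies $\operatorname{im}\mathbb B(\xi)=\ker\mathbb A(\xi)$ for all $\xi\ne0$.
\item \cite[Theorem~1.1]{KK}: let $\Lambda$ be a cone that spans a finite-dimensional space. Let $F$ be a real-valued, positively $1$-homogeneous function on that space which is convex on every line with direction in $\Lambda$. Then for each $\zeta\in\Lambda$ there is a linear function $\ell\le F$ with $\ell(\zeta)=F(\zeta)$.
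\end{itemize}
Composing $\B$ with the Laplacian if necessary, we assume that its order $l$ is positive. The fields $\B\phi$ are $\A$-free and take values in $\V_\A$.

We also use localized plane waves. Let $\zeta=\mathbb B(\xi)a$ with $\xi\ne0$, let $\chi\in C_c^\infty(\R^d)$, and let $h$ be smooth and $1$-periodic with mean zero. Choose a periodic $H$ with $H^{(l)}=h$. Then $\phi_n=n^{-l}\chi H(nx\cdot\xi)a$ satisfies
\begin{equation}\label{eq:wave}
\B\phi_n=\chi\,h(nx\cdot\xi)\,\zeta+O(1/n)
\end{equation}
uniformly, and the error vanishes in the interior of $\{\chi=1\}$. Below, $Q_0=(0,1)^d$ and $\T^d=\R^d/\mathbb Z^d$.

\subsection{Realizing concentration profiles}

\begin{proposition}\label{prop:realize}
Let $\A$ have constant rank, and let $\nu\in\SA$ be supported in $\V_\A$. There are $\A$-free fields $u_j\in C^\infty(\T^d;\V_\A)$ such that $|\{u_j\ne0\}|\to0$ and $\int_{\T^d}f(u_j)\,dx\to\dpr{f,\nu}$ for every continuous, positively $1$-homogeneous $f$.
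\end{proposition}

\begin{proof}
Let $\mathscr V$ be the set of finite positive measures on $\Sv\cap\V_\A$ for which such a sequence exists.

\medskip\noindent\emph{Step 1: separation.}
The set $\mathscr V$ is a cone, and a diagonal argument shows that it is weak-$*$ closed. It is also closed under addition. Indeed, given two sequences $(u_j)$ and $(v_j)$, pass to a subsequence of the second so that $\int_{\{v_j\neq0\}}|u_j|\to0$. For Lipschitz $f$, which suffice by density,
\[
|f(u_j+v_j)-f(u_j)-f(v_j)|\le2\operatorname{Lip}(f)\,|u_j|\,\mathbf 1_{\{v_j\ne0\}} .
\]

Suppose that $\nu\notin\mathscr V$. By the Hahn--Banach theorem there is a continuous, positively $1$-homogeneous $f$ on $\V_\A$ with $\dpr{f,\nu}<0\le\dpr{f,\nu'}$ for all $\nu'\in\mathscr V$. Increasing $f$ slightly, we may assume that it is Lipschitz. Define
\[
F(X)=\inf\Big\{\int_{Q_0}f(X+\B\phi)\,dx:\phi\in C_c^\infty(Q_0)\Big\}\le f(X),\qquad X\in\V_\A .
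\]

\medskip\noindent\emph{Step 2: $F\ge0$ on $\LA$.}
Fix $\phi\in C_c^\infty(Q_0)$, extended periodically, and let $\zeta\in\ker\mathbb A(\xi)$ with $\xi\in\mathbb Z^d\setminus\{0\}$. Let $v(x)=h(x\cdot\xi)$, where $h\ge0$ is smooth and $1$-periodic with mean one. Divide $\T^d$ into cubes $R$ of side $1/n$, and put
\[
u_n(x)=v(x)\zeta+\sum_{R\subset\{v>0\}}\mathbf 1_R(x)\,v(x_R)\,(\B\phi)(nx).
\]
This field is smooth and $\A$-free, and it vanishes where $v$ does. On every cube $R$ it equals $v(x_R)(\zeta+(\B\phi)(nx))+O(1/n)$, because $v=O(1/n)$ on the omitted cubes. Thus $\int g(u_n)\to\int_{Q_0}g(\zeta+\B\phi)$ for all continuous, positively $1$-homogeneous $g$.

The set $\{v>0\}$ can have arbitrarily small measure. Hence the measure $g\mapsto\int_{Q_0}g(\zeta+\B\phi)$ belongs to $\mathscr V$, and so $F(\zeta)\ge0$. As an infimum of uniformly Lipschitz functions that is finite at one point, $F$ is finite and Lipschitz. It is clearly positively $1$-homogeneous. The vectors $\zeta$ just considered are dense in $\LA$, because every element of $\LA$ has the form $\mathbb B(\xi)a$. Therefore $F\ge0$ on $\LA$.

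\medskip\noindent\emph{Step 3: $F$ is convex in the directions of $\LA$.}
Given $X$ and $\phi\in C_c^\infty(Q_0)$, divide $Q_0$ into small cubes $R$. In each of them, add to $\phi$ a rescaled, almost optimal test function for $F(X+\B\phi(x_R))$. As $f$ and $F$ are Lipschitz, refining the cubes gives
\[
F(X)\le\int_{Q_0}F(X+\B\phi)\,dx .
\]
Insert the waves \eqref{eq:wave}, let $n\to\infty$, and then let $\chi$ increase to $\mathbf 1_{Q_0}$. We obtain $F(X)\le\int_0^1F(X+h(s)\zeta)\,ds$ for all $\zeta\in\LA$ and all smooth periodic $h$ of mean zero. Approximating functions $h$ with two values proves the claim.

\medskip\noindent\emph{Step 4: conclusion.}
Let $\nu'\in\EA$ be supported in $\V_\A$. By the Kirchheim--Kristensen theorem there is a linear $\ell\le F\le f$ on $\V_\A$ with $\ell(\bar\nu')=F(\bar\nu')\ge0$. Hence $\dpr{f,\nu'}\ge0$. In the representation \eqref{eq:superpos} of $\nu$, almost every $\nu'$ is supported in $\V_\A$. So $\dpr{f,\nu}\ge0$, a contradiction.
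\end{proof}

\subsection{A staircase in an admissible cone}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}\textup{(iii)}]
Here $\B=\nabla$, and $\LA$ consists of the matrices of rank at most one. Choose pairwise non-parallel nonzero vectors $\xi_1,\dots,\xi_m\in\R^d$, and let $R_i$ be the matrix whose $i$-th row is $\xi_i$ and whose other rows vanish. A matrix $\sum x_iR_i$ lies in $\LA$ if and only if at most one $x_i$ is nonzero.

On the span of the $R_i$, use the linear coordinates $y_i=\sum_{i'\ne i}x_{i'}$. In these coordinates, $R_i$ has $i$-th entry $0$ and all other entries $1$. The open orthant $\{y_1,\dots,y_m>0\}$ is therefore disjoint from $\LA$.

For $h>0$ and $0<a<1$ define, in the coordinates $y$,
\[
Y_0=(1,\dots,1),\qquad Y_i=Y_{i-1}+hR_i,\qquad Y_i'=Y_{i-1}-aR_i\qquad(1\le i\le m).
\]
All these points lie in the open orthant. Moreover,
\[
Y_{i-1}=tY_i+(1-t)Y_i',\qquad Y_m=sY_0,\qquad\text{where }t=\frac a{a+h},\quad s=1+(m-1)h .
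\]
As $h\to0$, we have $\log(s^pt^m)=\big(p(m-1)-m/a\big)h+O(h^2)$. Since $p>m/(m-1)$, we can fix $a$, then $h$, and then $t_0\in(0,t)$ so that $s^pt_0^m>1$.

The convex hull of the points $Y_i,Y_i'$ is compact and disjoint from $\LA$. The same is true of its closed $r$-neighborhood $\Sigma$ in $\R^{m\times d}$, for small $r>0$. The cone $\K$ generated by $\Sigma$ is thus admissible.

Suppose that a smooth map has gradient $Y_{i-1}$ on a bounded open set $O$. Add to it a wave \eqref{eq:wave} with $\zeta=Y_i-Y_i'$ and with a cut-off $0\le\chi\le1$ supported in $O$ and equal to $1$ on most of $O$. As profile, use a slight mollification of the periodic function equal to $1-t$ on $[0,t)$ and to $-t$ on $[t,1)$. For large $n$, the new gradient takes values in $\Sigma$ on $O$, and it equals $Y_i$ on an open subset of measure at least $t_0|O|$.

Start from the linear map with gradient $Y_0$ and from $O=Q_0$. Perform this operation for $i=1,\dots,m$, each time on the open set produced by the previous step. Then repeat the cycle with all matrices multiplied by $s$, and so on. After $j$ cycles we have a smooth map $u_j$ with $\nabla u_j\in\K$, and $\nabla u_j=s^jY_0$ on a set of measure at least $t_0^{mj}$. Hence
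\[
\|\nabla u_j\|^p_{L^{p,\infty}(Q_0)}\ge|Y_0|^p(s^pt_0^m)^j\to\infty .
\]
On the other hand, there is a linear function $\ell$ with $|X|\le\ell(X)$ on $\K$. All modifications have compact support in $Q_0$, so $\int_{Q_0}|\nabla u_j|\le\int_{Q_0}\ell(\nabla u_j)=\ell(Y_0)$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$ on $\Omega'$, and replace $\mu$ by $\chi\mu$. By \eqref{eq:cutoff}, the equation now holds in $\R^d$, the data of lower order have mass at most $C_1N$, and $D$ has not increased. We allow $C_1$ to change from line to line.

\medskip\noindent\emph{Step 1: averages in the cone.}
Let $\Pi$ be the nearest-point projection onto $\K$, and let $\mu'=\Pi(\mu)$. Then $|\mu-\mu'|=\dist(\mu,\K)$. If $|\mu'|(Q)>0$, the vector $\mu'(Q)/|\mu'|(Q)$ lies in $\conv(\K\cap\Sv)$. By \eqref{eq:delta} and the Lipschitz continuity of $\eA$, every cube $Q$ satisfies
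\begin{equation}\label{eq:conecube}
\delta\,|\mu|(Q)\le\eA(\mu(Q))+C\dist(\mu,\K)(Q).
\end{equation}

\medskip\noindent\emph{Step 2: iteration.}
Let $\Phi(s)$ and $\Psi(s)$ be the suprema of $|\mu|(E)$ and of $D(E)$ over the Borel sets with $|E|<s$. By outer regularity, open sets give the same suprema. Take $\eps=\delta/2$ in Theorem~\ref{thm:cover}, with $C_0$ so large that $L\ge4^d$. Put $\theta=\log2/\log L$, which has the form $c\,\delta^{2d+9}$ and is less than $1$.

Sum \eqref{eq:conecube} over the cubes of Theorem~\ref{thm:cover}. For $Ls\le1$ this gives
\[
\Phi(s)\le\tfrac12\Phi(Ls)+C_1N(Ls)^{1/d}+C\delta^{-1}\Psi(Ls).
\]
For $0<s\le1$, iterate this $n$ times, where $L^ns\le1<L^{n+1}s$. We have $(L^is)^{1/d}\le4^{i-n}$ for $i\le n$, and $2^{-n}\le2s^\theta$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(s)\le C_1Ns^\theta+C\delta^{-1}\sum_{i\ge1}2^{-i}\Psi(L^is).
\end{equation}
For $s>1$ this inequality is trivial. Since $\Psi\le D(\Omega)$, part (i) follows.

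\medskip\noindent\emph{Step 3: the decomposition.}
Let $u$ be the density of $\mu$ on $\Omega'$, and let $u^*$ be the decreasing rearrangement of $|u|$. We may assume $N>0$. With the constants of (i), define $s_0\ge0$ by $C_1Ns_0^\theta=C\delta^{-1}D(\Omega)$. If $s_0\ge|\Omega'|$, take $g=0$.

Otherwise, choose $E_0\subset\Omega'$ of measure $s_0$ that carries the singular part of $\mu$ in $\Omega'$ and on which $|u|$ takes its largest values. Put $b=\mathbf 1_{E_0}\mu$ and $g=\mathbf 1_{\Omega'\setminus E_0}u$. By (i), $|b|(\Omega')\le2C\delta^{-1}D(\Omega)$ and
\[
g^*(s)=u^*(s+s_0)\le2C_1N(s+s_0)^{\theta-1}\le2C_1Ns^{\theta-1}.
\]
This proves (ii), after doubling the constants.

\medskip\noindent\emph{Step 4: the $L^p$ bound.}
Let $D\in L^p$, and put $D^{**}(s)=s^{-1}\int_0^sD^*$. Then $\Psi(s)\le sD^{**}(s)$, which tends to zero as $s\to0$. By \eqref{eq:Phi} and dominated convergence, $\Phi(s)\to0$, so $\mu$ is absolutely continuous. Moreover,
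\[
u^*(s)\le\frac{\Phi(s)}s\le C_1Ns^{\theta-1}+C\delta^{-1}\sum_{i\ge1}2^{-i}L^iD^{**}(L^is).
\]
The condition $p<p_0$ means $1-1/p<\theta$, so the first term belongs to $L^p(0,|\Omega'|)$. By Hardy's inequality, the $i$-th summand has $L^p$ norm at most $\frac p{p-1}L^{i(1-1/p-\theta)}\|D\|_{L^p}$. These bounds are summable, and (iii) follows.

\medskip\noindent\emph{Step 5: sequences.}
For a sequence as in the statement, $N_j$ is bounded and $D_j(\Omega)\to0$. Apply (i) to null sets and let $\Omega'$ exhaust $\Omega$. This gives $|\mu_j^s|(\Omega)\le C\delta^{-1}D_j(\Omega)\to0$. By (ii), on each $\Omega'$ the densities are the sum of a sequence bounded in $L^p$, for every $p<p_0$, and a sequence tending to zero in $L^1$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profiles}]
(i) Let $f$ be continuous and positively $1$-homogeneous, with $|f(X)|\le|X|$ and $\dpr{f,\nu}\ge0$ for all $\nu\in\EA$. We will show that
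\begin{equation}\label{eq:goal}
\int\psi\dpr{f,\nu_x^\infty}\,d\lambda\ge0\qquad\text{for all }\psi\in C_c^\infty(\Omega;[0,1]).
\end{equation}
This gives $\dpr{f,\nu_x^\infty}\ge0$ for $\lambda$-almost every $x$. Using a countable dense family of such $f$ and the Hahn--Banach theorem, we then get $\nu_x^\infty\in\SA$ almost everywhere.

Fix $\eta\in(0,1)$. The continuous function $\nu\mapsto\eA(\bar\nu)$ is positive on the compact set $\{\nu\in\Prob(\Sv):\dpr{f,\nu}\le-\eta\}$. Hence there is $C_\eta\ge1$ with $\dpr{f,\nu}\ge-\eta-C_\eta\eA(\bar\nu)$ for all $\nu\in\Prob(\Sv)$. Applied to the distribution of the polar of $\psi\mu_j$ on a cube $Q$, this reads
\begin{equation}\label{eq:fcube}
f(\psi\mu_j)(Q)\ge-\eta\,|\psi\mu_j|(Q)-C_\eta\,\eA\big((\psi\mu_j)(Q)\big).
\end{equation}

Write $\mu_j=u_j\Leb+\mu_j^s$, and let $N>0$ bound the masses $|\mu_j|(\Omega)$. For $s>0$, choose an open set $E_j$ with $|E_j|\le2N/s$ that contains $\{|u_j|>s\}$ and carries $\mu_j^s$. Apply Theorem~\ref{thm:cover} to $\psi\mu_j$ and $E_j$ with $\eps=\eta/C_\eta$, and let $U_j=U_j(s)$ be the union of the cubes. Then $E_j\subset U_j$, and both $U_j$ and the corresponding set $G$ have measure at most $2LN/s$. By \eqref{eq:cutoff}, the data of top order tend to zero in mass and the others stay bounded. Summing \eqref{eq:fcube} therefore gives
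\begin{equation}\label{eq:lower}
\liminf_{s\to\infty}\,\liminf_{j\to\infty}f(\psi\mu_j)(U_j)\ge-2\eta N .
\end{equation}

For $R>0$ let $F_R(X)=f(X)\min\{1,(|X|/R-1)_+\}$. Then $F_R\in\mathbf E(\V)$ and $F_R^\infty=f$. We have $|f-F_R|\le2R$ everywhere, and $|u_j|\le s$ outside $U_j$. So, for $s>R$,
\[
\Big|f(\psi\mu_j)(U_j)-\int\psi F_R(u_j)\,dx-\int\psi\,df(\mu_j^s)\Big|\le2R|U_j|+\int_{\{R<|u_j|\le s\}}\psi|u_j|\,dx .
\]
Put $\omega(R)=\int_\Omega\int_{\{|X|\ge R/2\}}|X|\,d\nu_x\,dx$. Testing \eqref{eq:YM} with a compactly supported integrand shows that the upper limit in $j$ of the last integral is at most $\omega(R)$. Also $|\int\psi\dpr{F_R,\nu_x}\,dx|\le\omega(R)$.

Now let $j\to\infty$, using \eqref{eq:YM} for $F_R$, and then let $s\to\infty$. By \eqref{eq:lower},
\[
\int\psi\dpr{f,\nu_x^\infty}\,d\lambda\ge-2\eta N-2\omega(R).
\]
Letting $R\to\infty$ and $\eta\to0$ proves \eqref{eq:goal}.

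\medskip
(iii) We first recall why profiles are supported in $\V_\A$; this is known \cite{AR}. Let $P$ be the orthogonal projection onto $\V_\A^\perp$. Then $P=P\mathbb A(\xi)^\dagger\mathbb A(\xi)$ for $\xi\neq0$. By constant rank, the pseudo-inverse $\mathbb A^\dagger$ is smooth away from the origin and homogeneous of degree $-k$.

Take $\Omega'\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline{\Omega'}$. Take also $\vartheta\in C_c^\infty(\R^d)$ equal to $1$ near the origin. On the Fourier side we see that
\[
P\chi\mu_j=\check\vartheta*(P\chi\mu_j)+\Theta*\A(\chi\mu_j),
\]
where $\Theta$ is the inverse Fourier transform of $\mathrm i^{-k}(1-\vartheta)P\mathbb A^\dagger$ and is smooth away from the origin. The distribution $\A(\chi\mu_j)$ is a sum of derivatives of measures of bounded mass, supported at a fixed positive distance from $\Omega'$. Hence $P\mu_j$ is bounded in $L^\infty(\Omega')$, say by $R$. Testing \eqref{eq:YM} with $F(X)=(|PX|-R)_+$ gives $\spt\nu_x^\infty\subset\V_\A$ for $\lambda$-almost every $x\in\Omega'$. Together with (i), this is the first assertion.

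Conversely, let $u_j$ be given by Proposition~\ref{prop:realize}, and put $v_j(x)=u_j(jx)$. For $F\in\mathbf E(\V)$ and $\eta>0$ there is a constant $C_{F,\eta}$ with
\[
|F(X)-F(0)-F^\infty(X)|\le\eta|X|+C_{F,\eta}\mathbf 1_{\{X\neq0\}} .
\]
Thus $\int_{\T^d}F(u_j)\to F(0)+\dpr{F^\infty,\nu}$. The functions $F(u_j)$ are bounded in $L^1(\T^d)$ and each $\psi\in C_c(\Omega)$ is uniformly continuous. It follows that $(v_j)$ generates $(\delta_0,\Leb,\nu)$. As $\Omega$ is bounded, $|\Omega\cap\{v_j\ne0\}|\to0$.

\medskip
(ii) Regard $\nu$ as a measure on $\Sv\times\{0\}$. By \eqref{eq:ext} it belongs to $\mathscr S_{\tilde\A}$. By Section~\ref{sec:ext}, $\tilde\A$ has constant rank and its wave cone spans. Proposition~\ref{prop:realize} gives periodic fields $(u_j,S_j)$ with $\A u_j=\sum_{|\beta|=k}\partial^\beta S_{j,\beta}$. Testing with $f(X,S)=|S|$ shows that $\int_{\T^d}|S_j|\to0$. So $v_j(x)=u_j(jx)$ is asymptotically $\A$-free in $\Omega$, and it generates $(\delta_0,\Leb,\nu)$ as in (iii).
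\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spread}]
For unit vectors $X\in H$ and $\zeta\in\LA$ we have $\dist(X,\R\zeta)\ge a$, that is, $|\dpr{X,\zeta}|\le\sqrt{1-a^2}$. Hence every $\zeta\in\LA$ satisfies
\[
|P_H\zeta|\le\sqrt{1-a^2}\,|\zeta|,\qquad\dist(\zeta,H)\ge a|\zeta| .
\]
If $\LA\ne\{0\}$, both are equalities for some unit vector $\zeta\in\LA$, by compactness.

For $\nu'\in\EA$, these bounds and Jensen's inequality give
\[
a|P_H\bar\nu'|\le\sqrt{1-a^2}\,\dist(\bar\nu',H)\le\sqrt{1-a^2}\int\dist(X,H)\,d\nu'(X).
\]
Integrating in \eqref{eq:superpos} proves the inequality. With $H=\R\bar\nu$ we also get $|\bar\nu|\le\int|P_H\bar\nu'|\,d\pi(\nu')\le\sqrt{1-a^2}$, which is the variance bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}\textup{(i)} and \textup{(ii)}]
Let $\Sigma=\K\cap\Sv$ in case (i), and $\Sigma=\K\cap\V_\A\cap\Sv$ in case (ii).

Suppose that a sequence of the relevant class concentrates and satisfies $\dist(\mu_j,\K)(\Omega)\to0$. A subsequence generates a triple with $\lambda(\Omega)>0$. By \eqref{eq:YM} with $F=\dist(\cdot,\K)$ and by Theorem~\ref{thm:profiles}, some $\nu\in\SA$ is supported in $\Sigma$. By \eqref{eq:superpos}, so is some $\nu'\in\EA$. Its barycenter lies in $\conv\Sigma\cap\LA$.

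Conversely, a point of $\conv\Sigma\cap\LA$ is the barycenter of a measure $\nu\in\EA$ supported in $\Sigma$. The fields $v_j(x)=u_j(jx)$ from the proof of Theorem~\ref{thm:profiles} generate $(\delta_0,\Leb,\nu)$, so they concentrate. Since $\Omega$ is bounded and $\int_{\T^d}\dist(u_j,\K)\to0$, they also satisfy $\int_\Omega\dist(v_j,\K)\to0$.

Finally, if $\conv(\K\cap\Sv)$ is disjoint from $\LA$, the cone that it generates is admissible and contains $\K$. The reverse implication was noted before \eqref{eq:delta}.
\end{proof}

\appendix
\section{Bounds on the multipliers}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:multiplier}]
We normalize the Fourier transform so that $\partial^\alpha$ has symbol $(\mathrm i\xi)^\alpha$. Let $b(\xi)=\mathbb A(\xi)Z$, so that $|b(\xi)|\ge\eps|\xi|^k$. Fix $\vartheta\in C_c^\infty(B_2)$ with $\vartheta=1$ on $B_1$, and define
\[
p(\xi)=(1-\vartheta(\xi))\,|b(\xi)|^{-2}\dpr{b(\xi),\cdot}\in\W^* .
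\]
The derivatives of order $i$ of $b\mapsto b/|b|^2$ are bounded by $C|b|^{-1-i}$. By the chain rule and homogeneity,
\[
|\partial^\gamma p(\xi)|\le C\eps^{-d-3}(1+|\xi|)^{-k-|\gamma|}\qquad\text{for }|\gamma|\le d+2 .
\]
Applying $p$ to the Fourier transform of \eqref{eq:ray} gives
\begin{equation}\label{eq:parametrix}
\hat w=m\hat\tau+\vartheta\hat w+\sum_{|\beta|<k}m_\beta\hat\sigma_\beta,\qquad m=-p\mathbb A,\quad m_\beta=\mathrm i^{|\beta|-k}\xi^\beta p .
\end{equation}

Say that a smooth symbol $a$ has order $-r$ if $|\partial^\gamma a(\xi)|\le C\eps^{-d-3}(1+|\xi|)^{-r-|\gamma|}$ for $|\gamma|\le d+2$. Split such a symbol into smooth dyadic pieces $a_j$, $j\ge0$. Integration by parts gives
\begin{equation}\label{eq:pieces}
|\check a_j(x)|+2^{-j}|\nabla\check a_j(x)|\le C\eps^{-d-3}\,2^{j(d-r)}(1+2^j|x|)^{-d-2}.
\end{equation}
The symbols $\vartheta$ and $m_\beta$ have order $-1$. Since $d-d/q<1/2$, their pieces satisfy $\|\check a_j\|_{L^q}\le C\eps^{-d-3}2^{-j/2}$. So the last two terms in \eqref{eq:parametrix} are the Fourier transform of a function $g_0$ with
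\[
\|g_0\|_{L^q}\le C\eps^{-d-3}\Big(\|w\|+\sum_{|\beta|<k}\|\sigma_\beta\|\Big).
\]

Let $\varphi$ be the standard Gaussian and $\varphi_t=t^{-d}\varphi(\cdot/t)$. There is $c_d>0$ with $Mw\le c_d\sup_t\varphi_t*w$. Define $\Gamma_t$ by $\hat\Gamma_t(\xi)=c_d\,m(\xi)\hat\varphi(t\xi)$. This is a Schwartz function. Because $m$ vanishes on $B_1$, it is a symbol of order $0$ uniformly in $t$. Summing \eqref{eq:pieces} over $j$ gives (i).

By \eqref{eq:parametrix}, $c_d\,\varphi_t*w=\Gamma_t*\tau+c_d\,\varphi_t*g_0$. Hence $Mw\le T^*\tau+CM|g_0|$, and (iii) follows from the maximal theorem in $L^q$.

For $f\in L^2$ we have $T^*f\le CM|(m\hat f)^\vee|$, so $T^*$ is bounded on $L^2$ with norm at most $C\eps^{-d-3}$. This bound and (i) are the hypotheses of the Calder\'on--Zygmund theorem \cite[Chapter~I, \S\S5--6]{Stein}, applied to the $\ell^\infty$-valued operator $f\mapsto(\Gamma_t*f)_t$, with finitely many rational $t$ at a time. It gives (ii) for $\tau\in L^1\cap L^2$.

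For a measure $\tau$, let $\tau_n$ be its mollifications. Then $\|\tau_n\|\le\|\tau\|$, and $\Gamma_t*\tau_n\to\Gamma_t*\tau$ pointwise for each $t$. So $T^*\tau\le\liminf_nT^*\tau_n$, and (ii) follows from Fatou's lemma.
\end{proof}

\end{document}
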